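\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ss}{\mathcal S}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{The Conley conjecture for open symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D40, 37J12}
\keywords{Periodic orbits, Conley conjecture, Floer homology, geometrically bounded manifold, action selector.}

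\begin{abstract}
Let $W$ be an open, geometrically bounded symplectic manifold whose symplectic form vanishes on spheres, for instance a cotangent bundle or a Liouville manifold. We prove that every compactly supported Hamiltonian diffeomorphism of $W$ other than the identity has infinitely many periodic points with non-zero action. If its fixed points with non-zero action are isolated, then every large prime occurs as a minimal period. The support need not be displaceable, the Hamiltonian may change sign, and $W$ need not be wide. We also show that the conclusion fails on general open manifolds.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The Conley conjecture predicts that a Hamiltonian diffeomorphism has infinitely many periodic points. On closed manifolds with $\omega|_{\pi_2}=0$ this is a theorem; see \cite{SZ,Hi,Gi,GG3,Ci}. On an open manifold, a compactly supported map fixes every point near infinity, and the real question is whether it has infinitely many periodic points with \emph{non-zero action}. So far the answer has been known in general dimension essentially only for maps with displaceable, or stably displaceable, support. In this paper we remove that restriction.

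All periodic orbits below are contractible, and fixed or periodic points are the initial points of such orbits. An orbit is \emph{simple} if it is not an iterate. A manifold $(W,\omega)$ is \emph{weakly exact} if $\omega|_{\pi_2(W)}=0$.

\subsection{The Conley Conjecture}

\begin{Theorem}\label{thm:main}
Let $(W,\omega)$ be open, connected, geometrically bounded and weakly exact. Let $H$ be a compactly supported Hamiltonian with $\varphi_H\neq\id$, and assume that the fixed points of $\varphi_H$ with non-zero action are isolated. Then there is a number $c\neq0$ and, for every sufficiently large prime $p$, a simple $p$-periodic orbit $x_p$ such that
\[
\frac1p\,(\text{action of }x_p)\to c .
\]
If $H\geq0$, only the fixed points with positive action need be isolated, and $c>0$.
\end{Theorem}

There may be infinitely many fixed points here, with actions accumulating at zero. If the fixed points with non-zero action are finite in number, they are isolated. Hence we obtain an unconditional statement.

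\begin{Corollary}\label{cor:main}
On an open, connected, geometrically bounded, weakly exact manifold, every compactly supported Hamiltonian diffeomorphism other than the identity has infinitely many periodic points with non-zero action.
\end{Corollary}

These results apply to cotangent bundles of closed manifolds, to Liouville manifolds of finite type, to twisted cotangent bundles with weakly exact magnetic form, and to infinite covers of closed weakly exact manifolds.

Let us compare them with earlier work. For $\R^{2n}$ the conjecture is due to Viterbo and to Hofer and Zehnder, \cite{Vi,HZ}. Maps with displaceable support were treated by Schwarz on closed aspherical manifolds, \cite{Sc}, and by Frauenfelder and Schlenk on convex ones, \cite{FS}. G\"urel, \cite{Gu}, proved a version of Theorem \ref{thm:main} for Hamiltonians supported near a nowhere coisotropic submanifold. She assumed in addition that $H\geq 0$, that $c_1|_{\pi_2(W)}=0$, and that $W$ is \emph{wide}, which means that $W$ carries arbitrarily large compactly supported autonomous Hamiltonians without non-constant contractible orbits of period at most one. She also pointed out that the conjecture was open for cotangent bundles.

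All these proofs rest on a bound, uniform in $k$, for the action selector of $\varphi_H^k$. No such bound holds for general supports; see \cite{Ma}. The versions of the conjecture for Hamiltonians quadratic at infinity on cotangent bundles, such as \cite{He}, require finitely many fixed points and so do not apply to compactly supported maps.

\subsection{The action selector}

The selector of \cite{Gu} is constructed for non-negative Hamiltonians on wide manifolds. In Section \ref{sec:selector} we construct one for all compactly supported Hamiltonians on any geometrically bounded, weakly exact manifold. It satisfies the triangle inequality and is non-degenerate. To this end we add to the Hamiltonian the function $\eps\sin\rho$, where $\rho$ is a smoothed distance function. This creates infinitely many orbits, but a Floer cylinder has to spend a definite amount of energy to cross many of the ripples. As a result, the complex of infinite chains is well defined. The general method of building Floer theory on geometrically bounded manifolds from confinement estimates is due to Groman, \cite{Gr}. The estimate we need has a short direct proof, which we include.

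The proof of Theorem \ref{thm:main} then splits according to the growth of the selector under iteration.

If the growth is sublinear, we compare the gaps in the action spectrum with the bound of Kislev and Shelukhin on the length of bars, \cite{KS}; cf.\ \cite{Sh}.

If the growth is linear, we find a symplectically degenerate maximum by the product argument of \cite{GG3,Ci}. Such a maximum forces new periodic orbits. On closed manifolds this goes back to Hingston and Ginzburg, \cite{Hi,Gi}; see \cite{BSWX} for the most general statement and a proof by power operations. Our argument uses Ginzburg's barrier functions, together with the product and the displacement of a small ball.

\subsection{The role of the hypotheses}

The isolation hypothesis in Theorem \ref{thm:main} is necessary. Following Zehnder, \cite{Ze}, equip $\T^3\times\R$, with coordinates $(x_1,x_2,x_3,r)$, with the form
\begin{equation}\label{eq:zehnder}
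dr\wedge dx_1+(dx_2-\sqrt2\,dx_1)\wedge dx_3 .
\end{equation}
The flow of a function $h(r)$ is a translation in the direction $\p_{x_1}+\sqrt2\,\p_{x_2}$, so all periodic points of its time-one map are fixed. Some hypothesis on $W$ is needed as well.

\begin{Theorem}\label{thm:example}
There is an open connected symplectic $8$-manifold with a compactly supported Hamiltonian diffeomorphism $\varphi\neq\id$ such that every periodic point of $\varphi$ is fixed and can be joined to infinity by a smooth path of fixed points.
\end{Theorem}

Two natural goals are not reached in this paper. We do not decide whether every open geometrically bounded manifold is wide, a question raised in \cite{Gu}; we only show that wideness is not needed for the Conley conjecture. We also do not know whether weak exactness can be dropped from Theorem \ref{thm:main}. The manifold in Theorem \ref{thm:example} is neither weakly exact nor geometrically bounded.

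\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes conventions and states the results we quote. Floer homology and the action selector are constructed in Section \ref{sec:selector}. The theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section \ref{sec:pf-main}, the manifold $(W^{2n},\omega)$ is open, connected, geometrically bounded and weakly exact. Coefficients are in $\Z_2$.

\subsection{Conventions}
Hamiltonians are smooth and one-periodic, and $i_{X_F}\omega=-dF$. We call $F$ \emph{constant at infinity} if it equals a constant $F_\infty$ outside a compact set. The action of a loop $x$ bounding a disk $D$ is
\[
A_F(x)=-\int_D\omega+\int_{S^1}F_t(x(t))\,dt .
\]
It does not depend on $D$. When $F$ is constant at infinity, the set $\Ss(F)$ of actions of one-periodic orbits is compact, nowhere dense, and contains $F_\infty$; see \cite{HZ,Sc}.

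Set $F^{\sharp k}_t=kF_{kt}$ and $\bar F_t=-F_{-t}$. The one-periodic orbits of $F^{\sharp k}$ are the $k$-periodic orbits of $F$. Those of $\bar F$ are the reversed orbits of $F$, with opposite actions. For compactly supported $F$ and $G$, the concatenation $F*G$ runs first $F$ and then $G$, each reparametrized to vanish near the ends of its time interval. If $F$ is supported in a set $B$ with $\varphi_G(B)\cap B=\emptyset$, then the fixed points of $\varphi_G\varphi_F$ are those of $\varphi_G$, they lie outside $B$, and
\begin{equation}\label{eq:displace}
\Ss(F*G)=\Ss(G).
\end{equation}
Two compactly supported Hamiltonians are \emph{equivalent} if their flows are homotopic with fixed ends through compactly supported Hamiltonian isotopies. Equivalent Hamiltonians have the same periodic points, with the same actions.

Let $N\geq0$ generate $c_1(\pi_2(W))$. Two cappings of an orbit are identified if $c_1$ vanishes on their difference. The Conley--Zehnder index $\mu$ and the mean index $\Delta$ of a capped orbit $\bar x$ are normalized so that $\mu=n$ at a non-degenerate maximum with small Hessian. Recapping changes both by elements of $2N\Z$, and $\Delta(\bar x^k)=k\Delta(\bar x)$.

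\subsection{Geometric boundedness}
\begin{Definition}
The manifold $(W,\omega)$ is \emph{geometrically bounded} if it has a complete metric, with curvature bounded above and injectivity radius bounded away from zero, and an almost complex structure $J_0$, such that $\omega$ is bounded and $\omega(X,J_0X)\geq c_0|X|^2$ for some $c_0>0$.
\end{Definition}

We use two consequences, proved in Sikorav's chapter of \cite{AL}. There are constants $r_0,C_0>0$ with the following properties.
\begin{itemize}
\item[(G1)] A loop of length $\ell<r_0$ bounds a disk $D$ with $|\int_D\omega|\leq C_0\ell^2$.
\item[(G2)] A compact connected non-constant holomorphic curve that passes through the center of a ball of radius $r<r_0$, and has no boundary in that ball, has area at least $r^2/C_0$ inside the ball.
\end{itemize}
The constants depend only on the bounds in the definition. All almost complex structures below are uniformly close to $J_0$ and may depend on the point of the domain. We fix a smooth proper function $\rho\colon W\to[0,\infty)$ with $|d\rho|\leq1$, obtained by smoothing half the distance to a point.

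\begin{Lemma}\label{lem:diam}
Let $u$ be a map of the disk $D_2\subset\R^2$ of radius $2$ to $W$ satisfying
\[
\p_su-Y_1+J(\p_tu-Y_2)=0,
\]
where the domain-dependent vector fields $Y_i$ are bounded by $M$. Then
\[
\diam u(D_1)\leq C(M)\Big(1+\int_{D_2}|du|^2\Big).
\]
\end{Lemma}

\begin{proof}
The graph of $u$ is holomorphic for an almost complex structure on $D_2\times W$ which is uniformly tamed by $\kappa\,ds\wedge dt+\omega$, where $\kappa$ depends only on $M$. Its area is at most a constant times $1+\int|du|^2$. The graph over $D_1$ is connected. It therefore contains the centers of disjoint balls of a fixed small radius, whose number is at least proportional to $\diam u(D_1)$. Apply (G2) in each ball.
\end{proof}

\subsection{Local Floer homology}
We write $\HF_*(F,Z)$ for the local Floer homology of an isolated compact set $Z$ of capped orbits with a common action. An orbit is \emph{strongly degenerate} if all its Floquet multipliers equal one. An integer $k$ is \emph{admissible} for an orbit if no multiplier other than $1$ is a $k$-th root of unity. For a given orbit, all large primes are admissible. An isolated capped orbit $\bar x$ is a \emph{symplectically degenerate maximum} (SDM) if $\Delta(\bar x)=0$ and $\HF_n(F,\bar x)\neq0$.

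We quote the following facts.
\begin{itemize}
\item[(LF1)] A non-degenerate capped orbit of a $C^2$-small perturbation of $F$, close to $\bar x$, satisfies $|\mu-\Delta(\bar x)|\leq n$. The inequality is strict unless $x$ is strongly degenerate, in which case $\Delta(\bar x)\in2\Z$. See \cite{SZ} and \cite[\S2.3]{GG2}.
\item[(LF2)] If $x$ is isolated and $k$ is admissible, then $x^k$ is isolated, and the groups $\HF_*(F^{\sharp k},\bar x^k)$ and $\HF_*(F,\bar x)$ agree up to a shift of degree. See \cite[Theorem 1.1 and Remark 1.2]{GG2}.
\item[(LF3)] If $x$ is isolated and $\HF_n(F^{\sharp k},\bar x^k)\neq0$ for infinitely many admissible $k$, then $\bar x$ is an SDM. See \cite[\S5.1]{GG2}.
\item[(LF4)] If $\bar x$ is an SDM, then $\HF_n(F,\bar x)=\Z_2$. For every large prime $p$, the $p$-th power of its generator under the local pair-of-pants product is non-zero. See \cite[\S5.2]{GG2} and \cite{Ci}.
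\item[(LF5)] Let $\bar x$ be an SDM with action $c$ of a compactly supported $F$, and let $\lambda>0$. After replacing $F$ by an equivalent Hamiltonian, $\bar x$ is a trivially capped constant orbit $z$, and in a Darboux chart centered at $z$ we have
\[
c-\lambda\pi|w|^2\leq F_t(w)<c=F_t(z)
\]
for all $t$ and all small $w\neq0$. See \cite[\S\S2.3, 4]{Gi} and \cite[\S5.1]{GG2}, and \cite{GG1} for capped orbits.
\end{itemize}
The first four statements are local. The contractible loops used in (LF5) are obtained by cutting off Hamiltonians near the capping disk, so they can be taken compactly supported.

\section{Action selectors in geometrically bounded manifolds}\label{sec:selector}

\subsection{Confinement}
Let $F$ be constant at infinity. An \emph{approximation} of $F$ is a Hamiltonian
\begin{equation}\label{eq:approx}
K=F+\eps\sin\rho+\eta,\qquad |\eta|\leq\eps/16,\quad |d\eta|\leq\eps,\quad 0<\eps\leq\eps_0,
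\end{equation}
all of whose one-periodic orbits are non-degenerate. The constant $\eps_0$ is fixed in Lemma \ref{lem:confine}. Non-degeneracy holds for generic $\eta$. By $K\to F$ we mean that $\eps\to0$ and that $\eta\to0$ and $J\to J_0$ in $C^\infty_{loc}$. The symbol $o(1)$ refers to this limit.

Every compact set meets only finitely many orbits of $K$. The orbits disjoint from the support of $F-F_\infty$ have length $O(\eps)$, and by (G1) their action is $F_\infty+O(\eps)$. The others lie in a fixed compact set and accumulate only on orbits of $F$ as $K\to F$. Hence all actions of $K$ lie within $o(1)$ of $\Ss(F)$. In particular, they are bounded.

Floer's equation is $\p_su+J_t(\p_tu-X_K)=0$. Along a solution the action has derivative $-e(s)$, where
\[
e(s)=\int_{S^1}\omega(\p_su,J_t\p_su)\,dt .
\]
The energy of the solution is $\int e(s)\,ds$.

\begin{Lemma}\label{lem:confine}
There are constants $\eps_0,C>0$, depending only on the geometric bounds, with the following property. Let $u\colon I\times S^1\to W$ solve Floer's equation for an approximation $K$ of $F$, where $I$ is an interval. Assume that the loops $u(s,\cdot)$ are contractible and avoid the support of $F-F_\infty$, and that $u$ has energy at most $E$. Then the function
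\[
r(s)=\int_{S^1}\rho(u(s,t))\,dt
\]
has oscillation at most $C(1+E)$.
\end{Lemma}

\begin{proof}
Set $A(s)=A_K(u(s,\cdot))-F_\infty$, so that $A'=-e$. Let $\ell(s)$ be the length of $u(s,\cdot)$. By Floer's equation and the Cauchy--Schwarz inequality,
\[
|r'|\leq L\sqrt e,\qquad \ell\leq L(\sqrt e+\eps)
\]
for a uniform constant $L$. Choose $e_0$ and $\eps_0$ so that $e\leq e_0$ implies $\ell<r_0$. For such $s$ we compute the action with the disk from (G1) and obtain
\begin{equation}\label{eq:small-loop}
|A-\eps\sin r|\leq C_0\ell^2+\eps\ell+\eps/16\leq L_1e+\eps/8 .
\end{equation}
Here $L_1$ is a uniform constant, and we have decreased $\eps_0$. We may also assume that $\eps_0<8L_1e_0$. Divide $I$ into the three sets
\[
I_0=\{e\leq\eps/8L_1\},\qquad I_1=\{\eps/8L_1<e\leq e_0\},\qquad I_2=\{e>e_0\}.
\]
On $I_2$ we have $\sqrt e\leq e/\sqrt{e_0}$, so $\int_{I_2}\sqrt e\leq E/\sqrt{e_0}$. On $I_1$, inequality \eqref{eq:small-loop} gives $|A|\leq10L_1e\leq10L_1e_0$. Since $A$ is monotone,
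\[
\int_{I_1}\sqrt e\,ds\leq\sqrt{10L_1}\int_{I_1}\frac{|A'|}{\sqrt{|A|}}\,ds\leq40L_1\sqrt{e_0}.
\]
Therefore
\begin{equation}\label{eq:variation}
\int_{I\setminus I_0}|r'|\,ds\leq C'(1+E)
\end{equation}
with a uniform constant $C'$.

Call the components of $\{\sin\geq1/2\}$ \emph{crests} and the components of $\{\sin\leq-1/2\}$ \emph{troughs}. They have length $2\pi/3$. On $I_0$ we have $|A-\eps\sin r|\leq\eps/4$. Thus, for $s\in I_0$, the value $A(s)$ is positive if $r(s)$ lies in a crest and negative if $r(s)$ lies in a trough.

Suppose that $r$ changes by $\Lambda$, in either direction. Then $r$ traverses a trough and afterwards the adjacent crest at least $\Lambda/2\pi-2$ times, during disjoint time intervals. The function $A$ is non-increasing, so these two traversals cannot both contain points of $I_0$. One of them therefore contributes at least $2\pi/3$ to the integral in \eqref{eq:variation}. This bounds $\Lambda$ as required.
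\end{proof}

Floer-theoretic operations are defined by Hamiltonian connections on surfaces with cylindrical ends. We use connections that are bounded together with their differentials along $W$, and that equal $K\,dt$ on each end for some approximation $K$. We also use the standard families of such data in which finitely many necks, each carrying an approximation, are stretched. The energy of a solution $u$ is
\begin{equation}\label{eq:energy}
E(u)=\sum A(\text{inputs})-\sum A(\text{outputs})+\int R(u).
\end{equation}
Here $R$ is the curvature, which equals $\p_sF^s\,ds\wedge dt$ for a homotopy $F^s$. The actions and the curvature are bounded, so the energy is bounded in each moduli problem.

\begin{Proposition}\label{prop:propagation}
In each of these moduli problems, the oscillation of $\rho\circ u$ is bounded by a constant independent of the solution $u$. The constant remains bounded as the approximations converge.
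\end{Proposition}

\begin{proof}
The domain is the union of a part of bounded size and of boundedly many cylinders on which $u$ solves Floer's equation for an approximation. By Lemma \ref{lem:diam}, the image of the first part has bounded diameter. The image of every loop in one of the cylinders has diameter at most some constant $D$.

Consider one of the cylinders, and let $\rho\leq R$ on the support of the corresponding function $F-F_\infty$. Lemma \ref{lem:confine} applies on every interval on which $r>R+D$. If the whole cylinder is such an interval, we are done. Otherwise $0\leq r\leq R+D+C(1+E)$ throughout.
\end{proof}

\subsection{Floer homology}\label{sec:floer}
Let $\CF_m(K)$ be the space of all formal sums, possibly infinite, of capped orbits of $K$ with $\mu=m$. Since $\rho$ is proper, Proposition \ref{prop:propagation} shows that the solutions with one prescribed asymptotic orbit, or passing through a prescribed point, lie in a compact set. No spheres bubble off, because $W$ is weakly exact. Hence the usual transversality, compactness and gluing theorems apply; see \cite{SZ,PSS,Sc}.

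Moreover, each output orbit is reached from only finitely many tuples of inputs. The differential, the continuation maps, the products and the chain homotopies between them therefore extend to infinite sums and satisfy the usual identities.

The chains supported on orbits with action less than $a$ form a subcomplex, and we obtain groups $\HF^I(K)$ for intervals $I=(a,b)$. If the ends of $I$ are outside $\Ss(F)$, continuation maps identify these groups for all $K$ close to $F$. We denote the result by $\HF^I(F)$. The ends of intervals are always chosen outside the relevant spectra. If $I'$ is obtained from $I$ by moving the ends to the right, there is a \emph{natural map} $\HF^I(F)\to\HF^{I'}(F)$. It is an isomorphism when the ends do not cross $\Ss(F)$.

A connection between Hamiltonians that are constant at infinity is modified on the ends so as to reach the approximations. This changes the curvature by $o(1)$. We need the following operations.

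\smallskip\noindent\emph{Continuation maps.} The linear homotopy from $F$ to $G$ raises the action by at most $\int\max(G_t-F_t)\,dt+o(1)$. A flat connection on the cylinder induces isomorphisms of all the groups $\HF^I$, with inverse given by the reflected connection. Equivalent Hamiltonians are joined by a flat connection.

\smallskip\noindent\emph{Products.} Map the pair of pants to a wedge of two circles carrying $F\,dt$ and $G\,dt$. The pull-back is a flat connection with inputs $F$, $G$ and output $F*G$. In the same way, a map from the surface with $k$ inputs and one output to a single circle gives a flat connection with inputs $F$ and output $F^{\sharp k}$. Under the resulting products, the action of the output exceeds the sum of the actions of the inputs by at most $o(1)$. The products are associative and commute with continuation maps.

\smallskip\noindent\emph{The unit.} Counting planes with one output gives a cycle in $\CF_n(K)$, in general an infinite one. Its class $[W]$ does not depend on the connection on the plane, is preserved by continuation maps, and satisfies $[W]\cdot[W]=[W]$.

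\smallskip\noindent\emph{Evaluation at a point.} Fix $z\in W$ and a non-increasing function $\beta(s)$ equal to $1$ for $s\leq0$ and to $0$ for $s\geq1$. Count the solutions for the homotopy $\beta(s)K$ that have one input and converge to $z$ as $s\to+\infty$. This gives a finitely supported cocycle $\nu_z$, which can be evaluated on infinite chains. We have $\nu_z([W])=1$. Indeed, after gluing the two planes and deforming the connection on the resulting sphere to zero, the only solution is the constant one. If such a solution $u$ has input $x$, then \eqref{eq:energy} reads
\begin{equation}\label{eq:cap}
A_K(x)=E(u)+\iint|\beta'(s)|\,K_t(u)\,ds\,dt .
\end{equation}

\smallskip\noindent\emph{Locality.} Let $Z$ be an isolated compact set of orbits of $F$ with action $c\neq F_\infty$. A Floer cylinder of small energy with one loop near $Z$ stays near $Z$. Hence $\HF(F,Z)$ is a direct summand of $\HF^I(F)$ for every short interval $I\ni c$, already at the chain level. If $c$ is isolated in $\Ss(F)$ and all orbits with action $c$ are isolated, then $\HF^I(F)$ is the sum of their local groups.

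Similarly, consider a connection with non-positive curvature and a solution that loses little action. On the compact part of the domain, this solution is close to a horizontal section along which the curvature vanishes. Consequently, on short intervals, products and monotone continuation maps restrict to their local versions. These statements concern compact subsets of $W$ and are proved as in the closed case; see \cite{GG2,GG3,Ci}.

\subsection{The selector}

\subsubsection{The definition}
Let $\sigma(K)$ be the infimum of those $a$ for which $[W]$ is represented by a cycle supported on orbits with action less than $a$. Since $\nu_z([W])=1$, formulas \eqref{eq:energy} and \eqref{eq:cap} give
\[
\int\inf K_t\,dt\leq\sigma(K)\leq\int\sup K_t\,dt .
\]
Continuation maps show that $\sigma$ is $1$-Lipschitz for the uniform norm. For a compactly supported $F$ we set
\[
\sigma(F)=\lim_{K\to F}\sigma(K).
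\]

\subsubsection{Properties of the selector}
Let $F$ and $G$ be compactly supported.
\begin{itemize}
\item[(AS1)] $\sigma(F)\in\Ss(F)$. If $\sigma(F)\neq0$ is isolated in $\Ss(F)$ and the orbits with this action are isolated, then one of them, suitably capped, has $\HF_n\neq0$.
\item[(AS2)] $\sigma(0)=0$ and $\sigma(F)-\sigma(G)\leq\int\max(F_t-G_t)\,dt$.
\item[(AS3)] Equivalent Hamiltonians have the same selector, and $\sigma(F*G)\leq\sigma(F)+\sigma(G)$. In particular, $\sigma(F)+\sigma(\bar F)\geq0$.
\item[(AS4)] If $F\geq0$ and $F\not\equiv0$, then $\sigma(F)>0$.
\item[(AS5)] If $\varphi_F\neq\id$, then $\sigma(F)+\sigma(\bar F)>0$.
\item[(AS6)] Let $s>\sigma(F)$ and $\bar s>\sigma(\bar F)$. If $I$ is a bounded interval and the closure of $I+\bar s$ does not contain $0$, then the natural map $\HF^I(F)\to\HF^{I+s+\bar s}(F)$ is zero.
\end{itemize}

\subsubsection{Proofs of the properties}

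\emph{(AS1)} The subcomplex below a level does not change while the level moves in a gap of the spectrum. Hence $\sigma(K)$ lies in the closure of $\Ss(K)$, and $\sigma(F)\in\Ss(F)$. In the second assertion, $[W]$ is represented below $\sigma(F)+\alpha$ but not below $\sigma(F)-\alpha$, for every small $\alpha>0$. Thus $\HF_n$ of the interval between these levels is non-zero, and locality applies.

\emph{(AS2)} and \emph{(AS3)} follow from the action estimates in Section \ref{sec:floer}, since continuation maps and products preserve $[W]$.

\emph{(AS4)} Choose $z$ with $\int F_t(z)\,dt>0$, and suppose that $\sigma(F)\leq0$. Then there are approximations $K_i\to F$ and solutions $u_i$, counted by $\nu_z$, whose inputs have action at most $o(1)$. We have $K_i\geq-o(1)$, so both terms on the right-hand side of \eqref{eq:cap} tend to zero. A subsequence of $u_i$ converges on the compactified region $\{s\geq0\}$ to a solution of zero energy. This solution is independent of $s$ and hence is the constant $z$. The second term in \eqref{eq:cap} then tends to $\int F_t(z)\,dt>0$, a contradiction.

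\emph{(AS5)} Take a ball displaced by $\varphi_F$ and a non-zero function $f\geq0$ supported in it. By \eqref{eq:displace}, (AS1) and (AS2), the function $\tau\mapsto\sigma((\tau f)*F)$ is continuous and takes values in the nowhere dense set $\Ss(F)$. It is therefore constant. Hence
\[
0<\sigma(f)=\sigma((f*F)*\bar F)\leq\sigma(f*F)+\sigma(\bar F)=\sigma(F)+\sigma(\bar F).
\]

\emph{(AS6)} This is the argument of \cite{KS}. Represent $[W]$ by a cycle $e$ for $F$ below the level $s$, and by a cycle $\bar e$ for $\bar F$ below the level $\bar s$. Multiplication by $\bar e$ and then by $e$ gives maps
\[
\HF^I(F)\to\HF^{I+\bar s}(F*\bar F)\to\HF^{I+\bar s+s}(F*\bar F*F).
\]
The middle group vanishes because $\Ss(F*\bar F)=\{0\}$. By associativity, multiplication by the cycle $\bar e\cdot e$ is zero.

This cycle represents $[W]$ for $L=\bar F*F$. All orbits of an approximation of $L$ have action $o(1)$, while $s+\bar s>0$. We may therefore replace $\bar e\cdot e$ by any other representative of $[W]$. Since $L$ generates a contractible loop, we can use the representative defined by a flat connection on the plane. Gluing this plane to the pair of pants produces a flat connection on a cylinder. Thus multiplication by $\bar e\cdot e$ is the natural map $\HF^I(F)\to\HF^{I+s+\bar s}(F)$ followed by an isomorphism. The natural map is therefore zero. \qed

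\section{Proofs}\label{sec:proofs}

\subsection{Symplectically degenerate maxima}

\begin{Proposition}\label{prop:sdm}
Let $H$ be compactly supported and let $\bar x$ be an SDM of $H$ with action $c\neq0$. Assume that the fixed points with action close to $c$ are isolated. Then, for every $\kappa>0$ and every sufficiently large prime $p$, there is a simple $p$-periodic orbit with action in $(pc-\kappa,\,pc+\kappa)$.
\end{Proposition}

\begin{proof}
\emph{Step 1: barriers.} We may assume that $H$ has the form given in (LF5), with $\lambda$ small. Write $y=\pi|w|^2$, and fix a closed ball $B'$ centered at $z$ on which the inequalities of (LF5) hold.

Let $d<r_0$ be less than half the distance from $\p B'$ to $\frac12B'$, and set $\hbar=d^2/C_0$. Choose a concentric ball $B\subset\frac12B'$ which is displaced by a compactly supported Hamiltonian $G$ with
\[
\gamma:=\int(\max G_t-\min G_t)\,dt<\tfrac14\min\{\hbar,\kappa\}.
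\]
Let $D=\{y\leq y_1\}$ be a smaller ball. Choose $\delta>0$ such that $H<c-\delta$ on the closure of $B\setminus D$, and choose $R>\max H$.

Define an autonomous Hamiltonian $H_+$, equal to $R$ near and outside $\p B$, and equal to $h(y)$ on $B$. The function $h$ equals $c$ on $[0,y_1]$, then decreases to $c-\delta$, and then increases to $R$. We require its only critical values to be $c$, $c-\delta$ and $R$. Choose also a Hamiltonian $H_-$, constant at infinity and equal to $c-2\lambda y$ on $B$, so that
\[
H_+\geq H\geq H_-,
\]
with both inequalities strict away from $z$. For every $k$, the points of $D$ form an isolated set of orbits of $kH_+$ with action $kc$.

\emph{Step 2: the local class.} On a small neighborhood of $D$, the functions $H_\pm$ are $C^2$-close to the constant $c$. Their maximum sets there are $D$ and $z$. Their local Floer homology is thus local Morse homology, and the monotone continuation map
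\[
\Z_2=\HF_n(H_+,D)\to\HF_n(H_-,z)=\Z_2
\]
is an isomorphism. By locality it factors through $\HF_n(H,\bar x)$. Hence the generator $v_+$ of the first group is sent to the generator $v$ of $\HF_n(H,\bar x)$.

Continuation maps commute with products. For a large prime $p$, the class $v_+^p\in\HF_n(pH_+,D)$ is therefore sent to
\[
v^p\in\HF_n(H^{\sharp p},\bar x^p),
\]
which is non-zero by (LF4).

\emph{Step 3: the class $v_+^p$ lifts to a longer interval.} Choose generic numbers
\[
a\in(pc-2\gamma,\,pc-\tfrac32\gamma),\qquad b\in(pc,\,pc+\tfrac12\gamma),\qquad\gamma'\in(\gamma,\tfrac32\gamma).
\]
For large $p$, the interval $[a,b]$ contains neither $p(c-\delta)$ nor $pR$. Let $K$ be a close approximation of $pH_+$. Represent $v_+^p$ by a cycle $\xi$ of the local complex of $D$. It consists of orbits near $D$, capped inside $B'$. We claim that $\xi$ is a cycle in $\CF^{(a,b)}(K)$.

First, every Floer cylinder contributing to $\p\xi$ in this complex lies in $B'$. Suppose that this fails along a sequence $K\to pH_+$. After a shift in $s$, the offending cylinders subconverge to a solution $u$ for $pH_+$ that meets $\p B'$. The loops of $u$ have action in $[a,b]$, so $E(u)\leq b-a<\hbar$. Along suitable sequences $s\to\pm\infty$, these loops converge to orbits with action in $[a,b]$, and such orbits lie in $B$. Outside $B$ the map $u$ is $J_0$-holomorphic. Applying (G2) to a ball of radius $d$ centered at a point of $\p B'$ gives $E(u)\geq\hbar$, a contradiction.

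Thus $\p\xi$ consists of orbits of index $n-1$ capped inside $B'$. Since $\xi$ is a cycle of the local complex, their actions lie in $[a,\,pc-\alpha]$ for some $\alpha>0$ independent of $K$. This interval contains no critical value of $pH_+$. The orbits of $\p\xi$ are therefore close to non-constant orbits of $pH_+$.

Along a non-constant orbit, $ph'(y)$ is a non-zero integer $j$. The linearized flow is the composition of a shear with $|j|$ full turns in each of the $n$ complex directions. Hence the mean index is $\pm2nj$, and by (LF1) all nearby orbits of $K$ have $|\mu|\geq n$. None has index $n-1$, so $\p\xi=0$.

\emph{Step 4: the lift dies.} For large $p$, the natural map
\begin{equation}\label{eq:dies}
\HF^{(a,b)}(pH_+)\to\HF^{(a+\gamma',\,b+\gamma')}(pH_+)
\end{equation}
is zero. To see this, put $F=p(H_+-R)$, which is supported in $B$ and equivalent to $F*0$. Passing from $pH_+$ to $F$ shifts all actions by $-pR$.

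The linear homotopies from $F*0$ to $F*G$ and back raise the action by at most $\gamma+o(1)$ in total, and their composition induces the natural map. So \eqref{eq:dies} factors through $\HF^I(F*G)$, where $I$ lies within $4\gamma$ of $p(c-R)$. By \eqref{eq:displace}, we have $\Ss(F*G)=\Ss(G)$, a compact set independent of $p$. Since $c<R$, the interval $I$ misses this set for large $p$, and $\HF^I(F*G)=0$.

\emph{Step 5: conclusion.} Suppose that $p$ is a large prime and that no simple $p$-periodic orbit has action in $(pc-\kappa,\,pc+\kappa)$. Then every $p$-periodic orbit with action in this interval is an iterated fixed point. The fixed points with action close to $c$ form a compact discrete set, so $c$ is isolated in $\Ss(H)$. For large $p$, the number $pc$ is thus the only point of $\Ss(H^{\sharp p})$ in the interval.

Consider the commutative diagram given by monotone continuation and the natural maps:
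\[
\begin{array}{ccc}
\HF_n^{(a,b)}(pH_+)&\longrightarrow&\HF_n^{(a+\gamma',\,b+\gamma')}(pH_+)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\HF_n^{(a,b)}(H^{\sharp p})&\longrightarrow&\HF_n^{(a+\gamma',\,b+\gamma')}(H^{\sharp p}).
\end{array}
\]
Both intervals contain $pc$ and lie in $(pc-\kappa,\,pc+\kappa)$, so the bottom arrow is an isomorphism. By Steps 2 and 3, the left arrow sends $[\xi]$ to a non-zero class, since the image of this class in a short interval around $pc$ is $v^p$. By Step 4, the top arrow is zero. This is a contradiction.
\end{proof}

\subsection{The Conley Conjecture}\label{sec:pf-main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The fixed points with action in a compact set not containing $0$ form a compact set. Under our hypothesis there are thus finitely many of them. It suffices to find $c\neq0$ with the following property.
\begin{itemize}
\item[$(*)$] For every small $\theta>0$ and every sufficiently large prime $p$, some simple $p$-periodic orbit has action in $p\,[c-\theta,\,c+\theta]$.
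\end{itemize}
By (AS3), the sequence $\sigma(H^{\sharp k})$ is subadditive. Hence the limit
\begin{equation}\label{eq:zeta}
\zeta(H)=\lim_{k\to\infty}\frac{\sigma(H^{\sharp k})}{k}=\inf_k\frac{\sigma(H^{\sharp k})}{k}
\end{equation}
exists, and $\zeta(H)+\zeta(\bar H)\geq0$. Replacing $H$ by $\bar H$ reverses all orbits and the signs of their actions. Therefore, by (AS5), we may assume that one of the following holds:
\begin{itemize}
\item[(I)] $\zeta(H)=\zeta(\bar H)=0$ and $\sigma(H)>0$;
\item[(II)] $\zeta(H)>0$.
\end{itemize}
If $H\geq0$, then $\sigma(H)>0$ by (AS4), and $\zeta(\bar H)\leq0$ by (AS2). In that case (I) or (II) holds for $H$ itself. Below we use only fixed points with positive action, and we find $c>0$. This will also prove the last assertion of the theorem.

\emph{Case (I).} Put $c=\sigma(H)$. By (AS1), some fixed point $x$ with action $c$ has non-zero local Floer homology. Take $\theta<c/2$ so small that $c$ is the only point of $\Ss(H)$ in $[c-\theta,\,c+\theta]$. Suppose that the conclusion of $(*)$ fails for arbitrarily large primes $p$. For these primes, $pc$ is the only point of $\Ss(H^{\sharp p})$ in $p\,[c-\theta,\,c+\theta]$.

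Let $I=p\,(c-\theta/2,\,c+\theta/2)$. For large $p$, the group $\HF^I(H^{\sharp p})$ is non-zero by (LF2) and locality. Set
\[
s=\sigma(H^{\sharp p})+1,\qquad\bar s=\sigma(\bar H^{\sharp p})+1 .
\]
Both numbers are $o(p)$, and $s+\bar s>0$. For large $p$, the natural map from $\HF^I(H^{\sharp p})$ to $\HF^{I+s+\bar s}(H^{\sharp p})$ is therefore an isomorphism. On the other hand, the closure of $I+\bar s$ does not contain $0$, so this map is zero by (AS6). This contradiction proves $(*)$.

\emph{Case (II).} Put $c=\zeta(H)$ and let $0<\theta<c$. Suppose that the conclusion of $(*)$ fails for an infinite set $\mathcal P$ of primes. We will show that $H$ has an SDM with action $c$, which contradicts Proposition \ref{prop:sdm}.

Discarding finitely many primes, we may assume that every $p\in\mathcal P$ exceeds $N$ and is admissible for all fixed points with action in $[c-\theta,\,c+\theta]$. For large $p\in\mathcal P$, the ratio $\sigma(H^{\sharp p})/p$ lies in the finite set $\Ss(H)\cap[c-\theta,\,c+\theta]$. Since it converges to $c$, it equals $c$ for large $p$. Fix such a prime and set $F=H^{\sharp p}$. The value $\sigma(F)=pc$ is isolated in $\Ss(F)$. The orbits with this action are iterated fixed points, and they are isolated by (LF2).

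We claim that one of them, suitably capped, is an SDM of $F$. Suppose not. By (LF1), a capped orbit with action $pc$ and $\HF_n\neq0$ has mean index in $[0,2n]$. There are finitely many such capped orbits, and by assumption their mean indices are non-zero. Hence these mean indices are all at least some $\Delta_0>0$. Choose a prime $m>2n/\Delta_0$ which is admissible for all of these orbits.

Let $\alpha>0$ be small, let $0<\alpha'<\alpha/m$, and let $K$ be a close approximation of $F$. Represent $[W]$ by a cycle $e$ below the level $pc+\alpha'$. The part of $e$ above $pc-\alpha$ is a cycle in the direct sum of the local complexes. After adding a boundary, we may assume that this part involves only those local complexes for which $\HF_n\neq0$.

The power $e^m$ represents $[W]$ for $F^{\sharp m}$. Suppose that it contains an orbit with action greater than $mpc-\alpha+m\alpha'$. Consider a solution contributing to this orbit. By \eqref{eq:energy}, all its inputs have action greater than $pc-\alpha$, and its energy is at most $\alpha+o(1)$. By locality, for small $\alpha$ the inputs are close to cappings of a single orbit of $F$. The output is close to the $m$-th iterate of that orbit, which is isolated by (LF2), and is capped by the sum of the input cappings. This capped iterate has mean index at least $m\Delta_0>2n$. The output has index $n$, which contradicts (LF1).

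It follows that
\[
\sigma(H^{\sharp pm})\leq mpc-\alpha+m\alpha'<mpc ,
\]
contrary to \eqref{eq:zeta}. The claim is proved.

Thus, for infinitely many $p\in\mathcal P$, the $p$-th iterate of one and the same fixed point $x$ with action $c$ is an SDM for some capping. By (LF1), $x^p$ is strongly degenerate. Since $p$ is admissible, so is $x$, and $\Delta(\bar x)\in2\Z$ for every capping of $x$. The SDM differs from $\bar x^p$ by a recapping, so $p\Delta(\bar x)\in2N\Z$. As $p>N$ is prime, this gives $\Delta(\bar x)\in2N\Z$.

Choose the capping with $\Delta(\bar x)=0$. Then $\bar x^p$ has mean index zero, so it is the SDM found above. Hence $\HF_n(H^{\sharp p},\bar x^p)\neq0$ for infinitely many admissible $p$. By (LF3), $\bar x$ is an SDM of $H$ with action $c$. This completes the proof.
\end{proof}

\subsection{The counterexample}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $M=\T^4\times S^2\times S^2$. Here $\T^4$ carries the form \eqref{eq:zehnder}, with $r\in\R/\Z$, and the spheres have areas $a_0\neq a_1$. Let $g_t$ be the circle action that rotates both spheres. It is generated by the sum $G$ of the two height functions, with ranges $[0,a_0]$ and $[0,a_1]$.

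Choose fixed points $z_0$ and $z_1$ of $g_t$ with $r(z_0)=0$ and $r(z_1)=1/2$, where $z_0$ lies over the pair of poles $(\max,\min)$ and $z_1$ over $(\min,\max)$. Then $G(z_i)=a_i$. Set $W=M\setminus\{z_0,z_1\}$.

In equivariant Darboux coordinates at $z_i$, the action $g_t$ is linear with weights $(0,0,1,-1)$, up to order. It is a loop in $SU(4)$ and hence contractible. Choose a contraction $A_{s,t}$ with $A_{1,t}=g_t$ and $A_{0,t}=A_{s,0}=A_{s,1}=\id$. For each $t$, cut off the quadratic Hamiltonian generating the path $s\mapsto A_{s,t}$ by a function of $|w|$. The time-one maps form a Hamiltonian loop $\chi_t$, supported in two small balls, which agrees with $g_t$ near $z_0$ and $z_1$.

All orbits of a compactly supported loop in a ball have zero action. Hence the compactly supported Hamiltonian generating $\chi_t$ has zero time average at $z_i$. The loop $\psi_t=g_t\chi_t^{-1}$ is the identity near $z_i$. It is generated by a Hamiltonian $G'_t$ which near $z_i$ equals a function $b_i(t)$ of time alone, with $\int b_i\,dt=a_i$.

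Let $h(r)$ equal $0$ on a closed arc around $r=0$, equal $1$ on a closed arc around $r=1/2$, and have no other critical points. Compose $\psi_t$ with the flow of $(b_0(t)-b_1(t))h$. The resulting isotopy is generated by
\[
H_t=G'_t+(b_0(t)-b_1(t))\,h\circ\psi_t^{-1}-b_0(t).
\]
This function vanishes near $z_0$ and $z_1$, so it has compact support in $W$.

Since $\psi_1=\id$, the map $\varphi_H$ is the time-one map of $(a_0-a_1)h$. It is the translation by $(a_0-a_1)h'(r)(\p_{x_1}+\sqrt2\,\p_{x_2})$, and it is not the identity. A point is periodic exactly when $h'(r)=0$, and it is then fixed. The set $\{h'=0\}\subset M$ has two components, each a connected manifold with boundary containing one of the points $z_i$ in its interior. Every fixed point in $W$ can therefore be joined to infinity by a smooth path of fixed points.
\end{proof}

\end{document}
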